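# Natural cohomology of general Steiner bundles on Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal S$ be the tautological bundle on a complex Grassmannian. We give a necessary and sufficient condition for a general map $\mathcal S^{a}\to\mathcal O^{b}$ to have maximal rank on sections of degree $d$. It follows that general Steiner bundles have natural cohomology on every Grassmannian and in every rank in which they exist. We also obtain the exact Plücker degree at which the Support Minors equations show that a general linear space of matrices contains no non-zero matrix of low rank. The proof identifies a degeneration of the map with a coboundary map for a semistable bundle on an elliptic curve.

**Keywords:** elliptic curves; Grassmannians; maximal rank; MinRank; natural cohomology; Steiner bundles; Wronski map

## 1. Introduction

A vector bundle has natural cohomology if each of its twists has at most one non-zero cohomology group. All its cohomology can then be read from the Hilbert polynomial. For a bundle presented by a general matrix, this property says that certain multiplication maps have maximal rank. These maps are very large and depend on few parameters, so maximal rank is not automatic.

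Ellia and Hirschowitz [8] raised the question for matrices of linear forms on projective space. Coskun, Huizenga and Smith [4] proved an asymptotic vanishing theorem there, in which both sizes of the matrix are replaced by a large multiple. Steiner bundles on Grassmannians were introduced by Arrondo and Marchesi [1]. For these bundles the multiplication maps are Young flattenings [13] of a general tensor. In degree one they are Koszul flattenings, studied for instance in [7], and they underlie the Support Minors method for the MinRank problem [3]. Crawley-Boevey's theorem [6] describes the ranks of such maps asymptotically, again after passing to multiples. On Grassmannians other than projective spaces, we know of no earlier result that decides maximal rank for arbitrary sizes and degrees.

In this paper, we answer the question for all Grassmannians, sizes and degrees. Projective spaces occur as the extreme cases. The main difficulty lies in the remaining ones, where a single linear form does not give an injective map $\mathcal S\to\mathcal O$. We use osculating flags in place of single forms, and we identify the resulting filtrations by means of the universal Plücker coordinates of Karp and Purbhoo [11].

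Section 2 introduces the bundles and the maps. Section 3 states the main theorems. Section 4 treats the range from which all other cases follow, and Section 5 lists some remaining questions. The longer proofs are in the appendices.

## 2. Steiner bundles and multiplication maps

We work over $\mathbb C$. Let $V$ have dimension $n=k+r$, with $k,r\ge1$, and let $G$ be the Grassmannian of $k$-dimensional subspaces of $V$. It has dimension $m=kr$. Let $\mathcal S\subset V\otimes\mathcal O$ be the tautological bundle and $\mathcal O(1)=\det\mathcal S^*$. Put
$$R_d=H^0(\mathcal O(d)),\qquad T_d=H^0(\mathcal S(d)),\qquad R=\bigoplus_{d\ge0}R_d .$$

The canonical bundle of $G$ is $\mathcal O(-n)$. We use the following consequences of Bott's theorem; see [15], Chapter 4.

* For $t\ge0$, the bundles $\mathcal O(t)$, $\mathcal S(t)$ and $\mathcal S^*(t)$ have no higher cohomology.
* For $-n<t<0$, the bundle $\mathcal O(t)$ has no cohomology, and $\mathcal S(t)$ has at most one non-zero cohomology group.
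* For $d\ge1$, the spaces $R_d$, $T_d$ and $H^0(\mathcal S^*(d))$ are the Schur modules of $V^*$ of shapes $(d^k)$, $(d^{k-1},d-1)$ and $(d+1,d^{k-1})$.

These modules are irreducible. Hence $R$ is generated by $R_1$, $T_d=R_{d-1}T_1$ and $H^0(\mathcal S^*(d))=R_dV^*$. Weyl's dimension formula gives
$$\dim T_d=\frac{kd}{r+d}\,\dim R_d. \tag{1}$$

Let $A$ and $B$ have dimensions $a,b\ge1$. A tensor in $A^*\otimes V^*\otimes B$ is the same as a map $\varphi:\mathcal S\otimes A\to\mathcal O\otimes B$. It induces
$$\varphi_d:T_d\otimes A\longrightarrow R_d\otimes B .$$
We say that $\varphi_d$ has maximal rank if it is injective or surjective. This is an open condition on $\varphi$, so one example proves it for general $\varphi$. If $\varphi$ is injective on every fibre, its cokernel is a *Steiner bundle of type $(a,b)$*.

The map $\varphi$ fails to be onto at a point $K\in G$ exactly when some non-zero $\xi\in B^*$ gives an $a\times n$ matrix $\xi\circ\varphi$ that vanishes on $K$. Such a $K$ exists exactly when this matrix has rank at most $r$. For $a>r$, these matrices form a cone of codimension $k(a-r)$. Therefore
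$$\text{a general }\varphi\text{ is a surjection of bundles}\iff b\le k(a-r). \tag{2}$$

Our aims are to decide when $\varphi_d$ has maximal rank and to deduce the cohomology of general Steiner bundles.

## 3. Main results

The answer is expressed through the following notion.

**Definition 1 (Exceptional triple).** A triple $(a,b,d)$ of positive integers is exceptional for $G$ if
$$k(a-r)<b<k\min\{a,d\}.$$

**Example 1.** Let $k=r=d=2$. Then $\dim T_2=\dim R_2=20$, so $\varphi_2$ is square when $a=b$. The triple $(a,a,2)$ is exceptional exactly for $a=1,2,3$.

The next two theorems are proved in Appendix B, using the results of Section 4.

**Theorem 1.** *Let $a,b,d\ge1$ and let $\varphi:\mathcal S^a\to\mathcal O^b$ be general. Then $\varphi_d$ has maximal rank if and only if $(a,b,d)$ is not exceptional. In that case*
$$\operatorname{rank}\varphi_d=\min\Big\{\frac{akd}{r+d},\,b\Big\}\dim R_d .$$

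**Theorem 2.** *Whenever Steiner bundles of type $(a,b)$ exist on $G$, the general one has natural cohomology.*

In Example 1, the matrix of $\varphi_2$ is thus singular for $a\le3$ and invertible for every $a\ge4$. In particular, the cases $a=5,6,7$ cannot be obtained as direct sums of smaller invertible ones.

The failure for an exceptional triple has a direct explanation. Since $b>k(a-r)$, the map $\varphi$ is not onto at some point, by (2). As $\mathcal O(d)$ is globally generated, $\varphi_d$ is not surjective.

Next put $j=\lfloor b/k\rfloor+1$, so that $j\le\min\{a,d\}$ and $b<kj$. The restriction of $\varphi$ to $\mathcal S^j$ has rank $b$ at a general point. Contraction with $\bigwedge^b\varphi$, that is, Cramer's rule, gives a non-zero map $\bigwedge^{b+1}(\mathcal S^j)\to\ker\varphi$. The bundle
$$\textstyle\bigwedge^{b+1}(\mathcal S^j)\otimes\mathcal O(j)\cong\bigwedge^{kj-b-1}\big((\mathcal S^*)^j\big)$$
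is globally generated. So $(\ker\varphi)(j)$ has a non-zero section, and multiplying it by $R_{d-j}$ shows that $\varphi_d$ is not injective. Theorem 1 says that there is no other obstruction.

**Example 2.** Let $H(\xi)$ be a general $a\times n$ matrix of linear forms in $\xi\in\mathbb C^b$, where $b\le(a-r)(n-r)$. No $\xi\ne0$ gives a matrix of rank at most $r$.

The Support Minors equations [3] state that every row of $H(\xi)$ lies in an unknown $r$-dimensional subspace. They are bilinear in $\xi$ and in the Plücker coordinates of that subspace, and they span the image of $\varphi_1$. Their multiples by forms of degree $d-1$ in the Plücker coordinates span the image of $\varphi_d$. By Theorem 1, these multiples span all forms of bidegree $(1,d)$, modulo the Plücker relations, if and only if
$$d\ \ge\ \frac{br}{a(n-r)-b}.$$
This holds up to and including the largest possible value $b=(a-r)(n-r)$.

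## 4. Maximal rank for $a\ge r+d$

Fix $d\ge1$ and put $N=r+d$. Let $P_j$ be the space of polynomials of degree less than $j$ in one variable $x$. We identify $V^*$ with $P_n$. For $s\in\mathbb C$, put
$$v_h=v_h(s)=(x-s)^{n-h},\qquad h=1,\dots,k .$$
Each $v_h$ defines a map $\mathcal S\to\mathcal O$, and hence a map $T_d\to R_d$.

**Definition 2 (Diagonal spaces).** For $1\le h\le k$, let
$$L_h(s)=\{v_h(\sigma):\ \sigma\in T_d,\ v_1(\sigma)=\dots=v_{h-1}(\sigma)=0\}\subseteq R_d .$$

The forms $v_1,\dots,v_k$ are independent on a general $K\in G$, so $(v_1,\dots,v_k):T_d\to R_d^k$ is injective. In a basis adapted to the successive kernels, its matrix is block triangular, and the $L_h(s)$ are the images of the diagonal blocks. Hence
$$\sum_{h=1}^k\dim L_h(s)=\dim T_d. \tag{3}$$

We need to describe these spaces for all $s$ at once. For this purpose we use a second model of $R_d$.

Let $\lambda=(k^r)$, a partition of $m$, and let $M$ be the corresponding irreducible representation of the symmetric group $\mathfrak S_m$. Regard $P_N^{\otimes m}$ as the polynomials in $z_1,\dots,z_m$ of degree less than $N$ in each variable. By Schur–Weyl duality,
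$$Y_N=(M\otimes P_N^{\otimes m})^{\mathfrak S_m}$$
is the Schur module $\mathbb S_\lambda(P_N)$.

For $K\in G$, choose a basis $f_1,\dots,f_r$ of $K^\perp\subset P_n$. For a partition $\nu\subseteq\lambda$, put
$$\Delta^\nu_s=\det\big(f_i^{(\nu_{r+1-j}+j-1)}(s)\big)_{i,j=1}^r .$$
For each $s$, these Plücker coordinates form a basis of $R_1$. The coordinate $\Delta_s^\varnothing$ is the Wronskian.

For any partition $\nu$, with irreducible character $\chi^\nu$, put
$$\alpha_X^\nu=\sum_{\pi\in\mathfrak S_X}\chi^\nu(\pi)\,\pi,\qquad
\beta^\nu_s=\sum_{\substack{X\subseteq\{1,\dots,m\}\\ |X|=|\nu|}}\alpha_X^\nu\prod_{i\notin X}(s-z_i). \tag{4}$$
We use the following part of the main theorem of [11], where the variables $z_i$ have the opposite sign.

**Lemma 1 (Karp–Purbhoo).** *For every $z\in\mathbb C^m$, the elements $\beta_0^\nu\in\mathbb C[\mathfrak S_m]$ commute and satisfy the quadratic Plücker relations.*

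These relations generate the ideal of $G$. Thus $\Delta_0^\nu\mapsto\beta_0^\nu$ defines an algebra homomorphism
$$\rho:R\longrightarrow\operatorname{End}(M)[z_1,\dots,z_m].$$
The space $Y_r=(\det P_r)^{\otimes k}$ has dimension one. Let $y_0$ span it.

**Proposition 1.** *We have $\rho(\Delta^\nu_s)=\beta^\nu_s$ on $M$ for all $s$ and all $\nu\subseteq\lambda$. The map $\Theta(f)=\rho(f)y_0$ is an isomorphism $R_d\to Y_N$.*

*Proof.* See Appendix A. ∎

**Remark 1.** For $k=1$, the vector $y_0$ is the Vandermonde determinant and $\Theta$ is a classical form of Hermite reciprocity. In general, $\Theta$ is a homogeneous version of the isomorphism of Mukhin, Tarasov and Varchenko [14] between functions on a Schubert cell and a module over the Bethe algebra. We need its compatibility with Definition 2.

Split $P_N=(x-s)P_{N-1}\oplus\mathbb C\cdot1$. This induces a grading $Y_N=\bigoplus_j Y^{j}(s)$, where $j$ counts the tensor factors in $\mathbb C\cdot1$. An entry of a semistandard tableau occurs at most once in each column, so $0\le j\le k$. The subspace
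$$Y^{\le j}(s)=Y^0(s)\oplus\dots\oplus Y^j(s)$$
consists of the elements that vanish whenever $j+1$ of the variables equal $s$.

**Proposition 2.** *For all $s$ and $1\le h\le k$, we have $\Theta(L_h(s))=Y^{\le k-h}(s)$.*

*Proof.* See Appendix A. ∎

**Example 3.** In Example 1, the spaces $Y^0,Y^1,Y^2$ have dimensions $6,8,6$. The space $L_1(s)$ consists of the quadrics vanishing on a plane in $G$ and has dimension $14$. The space $L_2(s)=\Delta_s^\varnothing R_1$ has dimension $6$.

We now place these filtrations at points of a curve. Let $C$ be an elliptic curve with $\operatorname{End}(C)=\mathbb Z$. Choose distinct $p_1,\dots,p_a\in C$ and distinct $s_1,\dots,s_a\in\mathbb C$. Define
$$\mathcal P=\ker\Big(P_N\otimes\mathcal O_C\longrightarrow\bigoplus_{i=1}^a\mathbb C_{p_i}\Big), \tag{5}$$
where the $i$th component takes the value of a section at $p_i$ and evaluates that polynomial at $s_i$. The bundle $\mathcal P$ has rank $N$ and degree $-a$.

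**Lemma 2.** *If $a\ge N$ and the pairs $(p_i,s_i)$ are general, then $\mathcal P$ is semistable.*

*Proof.* See Appendix A. ∎

Applying $\mathbb S_\lambda$ to (5) produces at $p_i$ the filtration of Proposition 2. This leads to the following result.

**Theorem 3.** *If $a\ge r+d$, then $\varphi_d$ has maximal rank for general $\varphi$, for every $b\ge1$.*

*Proof.* See Appendix A. ∎

The construction also applies to several Grassmannians at once.

**Theorem 4.** *Let $G_1,\dots,G_q$ be Grassmannians whose tautological bundles $\mathcal S_j$ have coranks $r_j$. Suppose that $d_j\ge1$ and $a_j\ge r_j+d_j$ for all $j$. Then a general map $\bigoplus_j\mathcal S_j^{a_j}\to\mathcal O^b$ on $G_1\times\dots\times G_q$ has maximal rank on sections of multidegree $(d_1,\dots,d_q)$.*

*Proof.* See Appendix A. ∎

## 5. Concluding remarks

We have determined all triples for which a general map $\mathcal S^a\to\mathcal O^b$ has maximal rank in degree $d$. Failure occurs exactly when the map is not onto at some point and Cramer's rule supplies a syzygy. Natural cohomology of general Steiner bundles follows.

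Several questions remain. We have not computed the rank for exceptional triples. Example 2 concerns forms of degree one in $\xi$, and our argument does not cover higher degrees in $\xi$. The proof uses the representation theory of $\mathfrak S_m$ in characteristic zero, and we make no claim in positive characteristic. Finally, an analogue of Proposition 2 for orthogonal or Lagrangian Grassmannians would allow the same method to be tried there.

## Appendix A: Proofs of the results in Section 4

### Proof of Proposition 1

Up to a scalar, $\alpha_X^\nu$ is the projector onto the $\nu$-isotypic component for $\mathfrak S_X$. By the branching rule, $\beta_s^\nu$ acts as zero on $M$ unless $\nu\subseteq\lambda$.

Let $X'$ have $|\mu|+1$ elements. The formula for an induced character and the branching rule give
$$\sum_{X\subset X',\ |X|=|\mu|}\alpha_X^\mu=\sum_{\nu=\mu+\square}\alpha_{X'}^\nu ,$$
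where $\nu$ runs over the partitions obtained by adding one box to $\mu$. Differentiating (4), we obtain on $M$
$$\frac{\partial}{\partial s}\beta_s^\mu=\sum_{\nu=\mu+\square,\ \nu\subseteq\lambda}\beta_s^\nu .$$
Differentiation of a determinant column by column shows that the $\Delta_s^\mu$ satisfy the same linear system. Since $\rho(\Delta_s^\nu)$ and $\beta_s^\nu$ agree at $s=0$, they agree for all $s$.

Each $\beta_s^\nu$ commutes with the diagonal action of $\mathfrak S_m$ on $M\otimes\mathbb C[z]$ and has degree at most one in each $z_i$. It therefore maps $Y_j$ into $Y_{j+1}$. Hence $\Theta(R_d)\subseteq Y_{r+d}$.

Let $\mathfrak a$ be the sum of the kernels of $\Theta$ over all degrees. It is a homogeneous ideal of $R$. Write $\Delta_s^\varnothing=\sum_{i=0}^m w_is^{m-i}$, with $w_i\in R_1$. Since $\beta_s^\varnothing=\prod_i(s-z_i)$, the element $w_i$ acts as $(-1)^ie_i(z)$, where $e_i$ is the elementary symmetric polynomial.

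A non-zero homogeneous polynomial in $m+1$ variables remains non-zero after substituting $1,-e_1,\dots,(-1)^me_m$. Thus $R/\mathfrak a$ contains a graded polynomial ring in $m+1$ variables. But $R$ is a domain of dimension $m+1$, so $\mathfrak a=0$.

Finally, $\dim R_d$ counts semistandard tableaux of shape $(d^k)$ with entries at most $k+r$. Likewise, $\dim Y_N$ counts those of shape $(k^r)$ with entries at most $r+d$; see [9]. Both sets are in bijection with plane partitions in a box with sides $k,r,d$. The injection $\Theta$ is therefore an isomorphism. ∎

### Proof of Proposition 2

Let $\Sigma_h\subset G$ be the locus where $v_1,\dots,v_h$ are dependent, and put $\Sigma_0=\varnothing$. For $h\geq1$, it is an irreducible Schubert variety that properly contains $\Sigma_{h-1}$. At a point of $\Sigma_h\setminus\Sigma_{h-1}$, the form $v_h$ is a combination of $v_1,\dots,v_{h-1}$. Hence every element of $L_h(s)$ vanishes on $\Sigma_h$.

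A point $K$ lies in $\Sigma_h$ exactly when $K^\perp$ contains a non-zero polynomial vanishing to order at least $n-h$ at $s$. The Plücker coordinates vanishing on $\Sigma_h$ are thus the $\Delta_s^\nu$ with $\nu_1+r-1<n-h$, that is, with $\nu_1\le k-h$. The homogeneous ideal of a Schubert variety in $R$ is generated by the Plücker coordinates that vanish on it [12]. Therefore
$$L_h(s)\subseteq\sum_{\nu_1\le k-h}\Delta_s^\nu R_{d-1}. \tag{6}$$

Fix such a $\nu$, an element $y\in Y_{N-1}$ and a set $Z$ of $k-h+1$ indices. Evaluate $\beta_s^\nu y$ at a point $z$ with $z_i=s$ for all $i\in Z$. In (4), only the terms with $X\supseteq Z$ can survive.

The vector $y(z)\in M$ is fixed by $\mathfrak S_Z$. Since $\alpha_X^\nu$ is central in $\mathbb C[\mathfrak S_X]$, the vector $\alpha_X^\nu y(z)$ is also fixed by $\mathfrak S_Z$, and it lies in the $\nu$-isotypic component. By Young's rule, that component has no non-zero $\mathfrak S_Z$-invariant vector when $\nu_1<|Z|$. So every term vanishes, and (6) gives
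$$\Theta(L_h(s))\subseteq Y^{\le k-h}(s). \tag{7}$$

It remains to compare dimensions. The character of $Y_N$ is symmetric and homogeneous of degree $m$ in $N$ variables. Hence $\sum_j j\dim Y^j(s)=(m/N)\dim Y_N$, and
$$\sum_{h=1}^k\dim Y^{\le k-h}(s)=\sum_{j=0}^k(k-j)\dim Y^j(s)=\frac{kd}{N}\dim Y_N=\dim T_d ,$$
by (1) and Proposition 1. In view of (3), all the inclusions (7) are equalities. ∎

### Proof of Lemma 2

We use a divisibility argument for canonically defined line bundles on an elliptic curve, of the kind used by Coskun, Larson and Vogt [5].

Suppose that the general $\mathcal P$ is not semistable. Over a dense open subset of $C^a\times\mathbb A^a$, the maximal destabilizing subbundles form a family $\mathcal F$; see [10], Section 2.3. Let $f<N$ be their rank and $e$ their degree. Since $\mathcal F$ destabilizes $\mathcal P$ and lies in a trivial bundle,
$$-a<-\frac{fa}{N}<e\le0. \tag{8}$$

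Let $g(p,s)\in C$ be the sum of a divisor of $\det\mathcal F$. A rational map from a smooth variety to an elliptic curve is a morphism, and it is constant on affine lines. Since $\operatorname{End}(C)=\mathbb Z$, we have
$$g(p,s)=g_0+\sum_i n_ip_i,\qquad n_i\in\mathbb Z .$$

The maximal destabilizing subbundle is unique. So $g$ is invariant under permutations of the pairs $(p_i,s_i)$, and all the $n_i$ are equal. Translating all the $p_i$ by $u\in C$ translates $\mathcal F$, and therefore changes $g$ by $eu$. It follows that $e=an_1$. By (8), $e=0$.

The Plücker coordinates of $\mathcal F\subset P_N\otimes\mathcal O_C$ are now sections of a line bundle of degree zero, and they are not all zero. That line bundle is therefore trivial and the coordinates are constant. Thus $\mathcal F=W\otimes\mathcal O_C$ for a non-zero subspace $W\subset P_N$. By (5), every polynomial in $W$ vanishes at $s_1,\dots,s_a$. This is impossible because $a\ge N$. ∎

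### Proof of Theorem 3

Choose $\mathcal P$ semistable, by Lemma 2, and put
$$\mathcal E=\mathbb S_\lambda(\mathcal P)\otimes\mathcal O_C\big(k(p_1+\dots+p_a)\big).$$
In characteristic zero, tensor products of semistable bundles on a curve are semistable; see [10], Chapter 3. So are their direct summands. Hence $\mathcal E$ is semistable.

Let $\tau_i$ be a local parameter at $p_i$. Near $p_i$, the bundle $\mathcal P$ is generated by $(x-s_i)P_{N-1}$ and $\tau_i\cdot1$. Therefore $\mathcal E$ is locally
$$\bigoplus_{j=0}^k\tau_i^{\,j-k}\,Y^j(s_i)\otimes\mathcal O_C .$$
Identify $Y_N$ with $R_d$ through $\Theta$. By Proposition 2, there is an exact sequence
$$0\to R_d\otimes\mathcal O_C\to\mathcal E\to\bigoplus_{i=1}^a\Pi_i\to0, \tag{9}$$
where $\Pi_i$ is supported at $p_i$ and consists of the principal parts $\sum_{h=1}^k f_h\tau_i^{-h}$ with $f_h\in L_h(s_i)$.

Let $\mathcal L$ be a general line bundle of degree $-b$ on $C$, and trivialize it near each $p_i$. Then $H^0(\mathcal L)=0$, and we may take $B=H^1(\mathcal L)$. Let $\gamma_{ih}\in B$ be the class of the principal part $\tau_i^{-h}$. After tensoring (9) with $\mathcal L$, the coboundary map is
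$$\delta:\bigoplus_{i,h}L_h(s_i)\longrightarrow R_d\otimes B,\qquad (f_{ih})\longmapsto\sum_{i,h}f_{ih}\otimes\gamma_{ih}.$$
Its kernel is $H^0(\mathcal E\otimes\mathcal L)$ and its cokernel is $H^1(\mathcal E\otimes\mathcal L)$.

A semistable bundle on $C$ has $H^0=0$ if its degree is negative, and $H^1=0$ if its degree is positive. If its degree is zero, it is an iterated extension of line bundles of degree zero [2], so a general twist of degree zero has no cohomology. In every case $\delta$ has maximal rank.

We now obtain $\delta$ as a limit. For $\varepsilon\ne0$, define $\varphi^\varepsilon$ on the $i$th copy of $\mathcal S$ by
$$\sigma\longmapsto\sum_{h=1}^k\varepsilon^h\,v_{ih}(\sigma)\otimes\gamma_{ih},\qquad v_{ih}=v_h(s_i).$$
Split the $i$th copy of $T_d$ as $\bigoplus_hT^{ih}$, where $T^{ih}$ is a complement of $\ker(v_{i1},\dots,v_{ih})$ in $\ker(v_{i1},\dots,v_{i,h-1})$. Then $v_{ih}$ maps $T^{ih}$ isomorphically onto $L_h(s_i)$. For $\sigma\in T^{ih}$,
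$$\varepsilon^{-h}\varphi^\varepsilon_d(\sigma)=v_{ih}(\sigma)\otimes\gamma_{ih}+O(\varepsilon).$$
After an invertible rescaling of its columns, $\varphi_d^\varepsilon$ thus tends to $\delta$ as $\varepsilon\to0$. Hence $\varphi_d^\varepsilon$ has maximal rank for general $\varepsilon$. ∎

### Proof of Theorem 4

Construct a semistable bundle $\mathcal E_j$ for each factor as above, on the same curve and with disjoint sets of points. The tensor product $\mathcal E=\bigotimes_j\mathcal E_j$ is semistable and contains the trivial bundle with fibre $\bigotimes_jH^0(G_j,\mathcal O(d_j))$.

Near a point used for the $j$th factor, the other factors are unmodified. The quotient at that point is therefore the corresponding space $\Pi_i$ tensored with $\bigotimes_{l\ne j}H^0(G_l,\mathcal O(d_l))$. As before, the coboundary map for $\mathcal E\otimes\mathcal L$ has maximal rank. It is the limit obtained by applying the preceding rescaling to each copy of each $\mathcal S_j$. ∎

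## Appendix B: Proofs of Theorems 1 and 2

### Proof of Theorem 1

Section 3 shows that maximal rank fails for exceptional triples. Suppose that $(a,b,d)$ is not exceptional. By Theorem 3, we may assume $a<r+d$. At least one of the following cases occurs.

*Case $b\ge ka$.* A general $\varphi$ is injective at a general point of $G$. Hence $\varphi_d$ is injective.

*Case $b\ge kd$.* By Theorem 3 and (1), a general map $\mathcal S^{r+d}\to\mathcal O^b$ is injective on sections of degree $d$. So is its restriction to $a$ of the summands.

*Case $b\le k(a-r)$.* Put $d_0=a-r$, so that $1\le d_0<d$. By (1), the source of $\varphi_{d_0}$ has dimension $kd_0\dim R_{d_0}\ge b\dim R_{d_0}$. By Theorem 3, $\varphi_{d_0}$ is surjective. Multiplying by $R_{d-d_0}$ shows that $\varphi_d$ is surjective.

The formula for the rank follows from (1). ∎

### Proof of Theorem 2

Let
$$0\to\mathcal S\otimes A\to\mathcal O\otimes B\to F\to0$$
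define a general Steiner bundle. For $t\ge0$, the bundle $F(t)$ has no higher cohomology. For $-n<t<0$, we have $H^i(F(t))=H^{i+1}(\mathcal S(t))\otimes A$, which is non-zero for at most one $i$.

For $t\le-n$, Serre duality reduces the question to $F^*(d)$ with $d=-t-n\ge0$. Its only possible non-zero groups are $H^0$ and $H^1$. They are the kernel and the cokernel of
$$R_d\otimes B^*\longrightarrow H^0(\mathcal S^*(d))\otimes A^*. \tag{10}$$
For $d=0$, this is a general linear map $B^*\to V^*\otimes A^*$, so it has maximal rank. If $b\ge na$, it is onto, and then (10) is onto for every $d$.

Suppose that $b<na$. Then $B^*$ is a general subspace of $V^*\otimes A^*$. Let $B'$ be the quotient, of dimension $b'=na-b$. The bundle $\mathcal U=\ker(V^*\otimes\mathcal O\to\mathcal S^*)$ is the tautological bundle when $G$ is viewed as the Grassmannian of $r$-dimensional subspaces of $V^*$.

The subbundles $\mathcal O\otimes B^*$ and $\mathcal U\otimes A^*$ span $\mathcal O\otimes V^*\otimes A^*$ and meet in $F^*$. Hence there is an exact sequence
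$$0\to F^*\to\mathcal U\otimes A^*\xrightarrow{\ \psi\ }\mathcal O\otimes B'\to0,$$
with $\psi$ general. For $d\ge1$, the groups $H^0(F^*(d))$ and $H^1(F^*(d))$ are the kernel and the cokernel of $\psi_d$.

Apply (2) with $k$ and $r$ exchanged. Since $\psi$ is onto, $b'\le r(a-k)$, so no triple $(a,b',d)$ is exceptional for this Grassmannian. By Theorem 1, a general $\psi$ has maximal rank in each of the finitely many degrees $1,\dots,a-k$. By (1), it is surjective in degree $a-k$, and hence in all larger degrees. Thus every twist of $F$ has at most one non-zero cohomology group. ∎
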